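\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\Nr}{\mathrm N}
\newcommand{\Mr}{\mathrm M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\Der}{\mathrm D}
\newcommand{\Mir}{\mathrm{Mir}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Hom}{\operatorname{Hom}}
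\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cone}{\operatorname{cone}}

\newtheorem*{conj}{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem*{conv}{Convention}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large Monodromy and Fourier--Mukai Kernels on the\\[3pt]
Integral K-Theory of Toric Mirror Pairs}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{abstract}
Let $W$ and $M$ be mirror Calabi--Yau complete intersections in toric
varieties. Horja identified the monodromy of $M$ along an edge of the
secondary polytope with the action of an explicit complex on $W\times W$.
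His proof applies to the toric part of the complex cohomology of $W$. We
prove the identification on the whole of integral topological K-theory,
including the non-toric, odd and torsion classes, and we extend it from
edges to all loops in the complement of the discriminant. Each loop
determines an algebraic kernel that induces its monodromy, and for an edge
this is Horja's kernel. One isomorphism $K^*(M)\cong K^{*+\dim W}(W)$ serves
for the loops of both families. The results hold for all Batyrev--Borisov
pairs, orbifolds included.
\end{abstract}

\section{Introduction}

Homological mirror symmetry \cite{Ko} predicts an equivalence between the
Fukaya category of a Calabi--Yau manifold $M$ and the bounded derived
category $\Der(W)$ of its mirror. Monodromy acts on the first category, and
a kernel $\cE\in\Der(W\times W)$ acts on the second by a Fourier--Mukai
functor $\Phi_\cE$. Kontsevich drew the following consequence in a 1996
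lecture, recorded in \cite{H1}.

\begin{conj}
Mirror symmetry identifies the cohomologies of $M$ and $W$ in such a way
that the monodromy of every loop in the complex moduli space of $M$ is the
action of a kernel in $\Der(W\times W)$. The kernel should define an
autoequivalence.
\end{conj}

Horja \cite{H1} studied the conjecture for the mirror pairs of Batyrev and
Borisov \cite{BB}. To an edge $F$ of the secondary polytope issuing from a
smooth phase he attached a loop $\gamma_F$ and a kernel $\cE^\bullet(F)$.
His main theorem \cite[Theorem 4.21]{H1} matches their actions, under two
combinatorial assumptions (Conditions 3.1 and 4.1 there). The proof is by
analytic continuation of hypergeometric series. It therefore concerns only
the classes in $H^*(W,\CC)$ that come from the ambient toric variety. For the
octic threefold in $\PP(2,2,2,1,1)$ these span $6$ dimensions out of $180$,
and the kernel acts non-trivially on the others (example \ref{ex:octic}).

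The theorem has since been strengthened in several ways. Invertibility of
such kernels is proved in \cite{H2} and, in terms of variation of GIT, in
\cite{HLS}. Analytic continuation between adjacent phases is matched with a
Fourier--Mukai functor by Borisov and Horja \cite{BH} and by Han \cite{Han}
for toric stacks, and by Coates, Iritani and Jiang \cite{CIJ} for the ambient
part of a complete intersection. Iritani \cite{Ir} describes the integral
structure on the ambient part. \v Spenko and Van den Bergh \cite{SV} treat
all loops for the GKZ systems of quasi-symmetric toric data. The
categorical question is surveyed in \cite{BHH}.

Beyond the ambient part there are dualities of Hodge numbers (see \cite{HL}
and its references), and Borisov's flat connection on stringy cohomology over
$\CC$ \cite{Bo}. Over the integers the groups to compare are the topological
K-groups. Treumann \cite{Tr} discusses their conjectural exchange under
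mirror symmetry, and Batyrev and Kreuzer \cite{BK} checked the exchange of
torsion for threefold hypersurfaces. These works do not compare the monodromy
around the discriminant with kernels.

The main result of this work (theorem \ref{thm:main}) makes that comparison
on the full K-groups. For every Batyrev--Borisov pair of dimension $d$ we
construct an isomorphism
\[
\Mir: K^*(M)\longrightarrow K^{*+d}(W)
\]
with three properties.
\begin{enumerate}
\item The monodromy of \emph{every} loop in the complement of the
discriminant of $M$ becomes the action of a kernel in $\Der(W\times W)$.
\item For the loop $\gamma_F$ the kernel is $\cE^\bullet(F)$. Neither of the
two assumptions of \cite{H1} is needed.
\item The same isomorphism has both properties with $W$ and $M$ exchanged.
\end{enumerate}
Both $W$ and $M$ may be orbifolds, in which case $K^*$ is orbifold K-theory.
For manifolds, the Chern character turns these into statements about all of
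$H^*(M,\CC)$ and $H^*(W,\CC)$.

This proves the first sentence of the conjecture, over $\ZZ$, for the
polynomial deformations of toric mirror pairs. We do not prove the second
sentence for a general loop. Its kernel comes from a unit in a K-theoretic
convolution ring, but we do not show that it can be chosen to be an
equivalence. Nor do we identify it with $\cE^\bullet(F)$ for faces $F$ of
higher dimension, as proposed in \cite[Conjecture 4.7]{H1}. Corollary
\ref{cor:rigid} reduces any identification of that kind to a computation with
cycles in a torus.

The work is organized as follows. Section \ref{sec:gen} collects the toric
geometry and the K-theory that we use. In section \ref{sec:mon} we attach to
each phase on one side a constructible sheaf of spectra on the affine toric
variety of the other side. All morphisms between these sheaves come from
algebraic kernels (proposition \ref{prop:full}). The same sheaves compute the
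vanishing cycles of the mirror potential (theorem \ref{thm:eta}). It follows
that every path has a kernel (theorem \ref{thm:path}), which we compute for
edges in theorem \ref{thm:edge}. Section \ref{sec:fm} passes to the complete
intersections.

Several of the tools are borrowed. Sheaves of $\KU$-modules are used for
mirror symmetry in \cite{Tr}. Proposition \ref{prop:T} is an equivariant
instance of topological T-duality \cite{BEM,BRS}. The passage from
equivariant objects on a toric variety to constructible ones on its dual is
analogous to the Koszul duality of Braden and Lunts \cite{BL}, and
proposition \ref{prop:full} is modelled on the convolution algebras of
\cite{CG}. The skeleton $\Lambda$ is that of \cite{FLTZ,RSTZ}. Sections that
represent line bundles go back to \cite{Ab}, and inequality
(\ref{eq:window}) is the grade restriction rule of \cite{HHP}.

\section{Toric Varieties and K-Theory}\label{sec:gen}

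\subsection{Generalities about Toric Stacks}

Let $\Nr$ and $\Mr$ be dual lattices of rank $n$, and let $C\subset\Nr_\RR$
and $C^\vee\subset\Mr_\RR$ be dual reflexive Gorenstein cones \cite{BB}. Fix
sets $\cA\subset C$ and $\cB\subset C^\vee$ of lattice points of degree one
which generate the two cones. Let $\LL\subset\ZZ^\cA$ be the lattice of
relations among the elements of $\cA$. Put
\[
Q=\Spec\CC[C^\vee\cap\Mr],\quad \check Q=\Spec\CC[C\cap\Nr],\quad
T=\Nr_\RR/\Nr,\quad \check T=\Mr_\RR/\Mr .
\]
The monomials on $Q$ and $\check Q$ are written $z^m$ and $t^v$.

\begin{conv}
These data are symmetric in $\Nr$ and $\Mr$. We use every construction and
statement on both sides, and mark the second version by a check.
\end{conv}

For a face $\theta$ of $C$, let $\Nr_\theta=\Nr\cap\RR\theta$, with dual
lattice $\Mr_\theta$ and compact torus $T_\theta\subset T$. The face defines
an affine chart $Q_\theta\subset Q$, whose closed orbit $O_\theta$ has
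stabilizer $T_\theta$ in $T$. It also defines the chart
$\check Q^\theta\subset\check Q$ on which $t^v\ne0$ for all $v\in\theta$.
The closed orbit of this chart is $\check O^\theta=\Hom(\Nr_\theta,\CC^*)$.

A regular triangulation $\cT$ of $\cA$ defines a smooth Deligne--Mumford
stack, called a {\bf phase}:
\[
X=[U/G],\qquad U=\{x\in\CC^\cA:\{v:x_v=0\}\in\cT\},\qquad
G=\ker\big((\CC^*)^\cA\to T_\CC\big).
\]
It is proper over $Q$. The vector group $\LL_\RR\subset G$ acts freely and
properly on $U$, so
\begin{equation}\label{eq:cox}
[U/U(1)^\cA]\cong[X/T]\times\LL_\RR .
\end{equation}
Let $L_v=\cO(D_v)$ be the equivariant line bundle of $D_v=\{x_v=0\}$, and put
$L^\nu=\bigotimes L_v^{\nu_v}$ for $\nu\in\ZZ^\cA$. We write $K_0^T$ for the
Grothendieck group of $T_\CC$-equivariant coherent sheaves. Since $U$ is open
in a vector space, the $L^\nu$ generate $K_0^T(X)$. For a maximal simplex
$\sigma$, let $\cO_\sigma$ be the structure sheaf of the fixed point
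$\bigcap_{v\in\sigma}D_v$.

After splitting the torus, the part of $X$ over $Q_\theta$ becomes
$O_\theta\times X^\theta$. Here $X^\theta$ is the stack of the induced
triangulation of $\theta$ in $\Nr_\theta$. The reduced preimage of $O_\theta$
is $O_\theta\times B_\theta$, where $B_\theta\subset X^\theta$ is compact.

\begin{lemma}\label{lem:cells}
The stack $B_\theta$ is filtered by invariant cells $[\CC^e/\Gamma_\sigma]$,
one for each simplex $\sigma$ of top dimension in $\theta$, where
$\Gamma_\sigma=\ker(U(1)^\sigma\to T_\theta)$. The compactly supported
K-theory $K^*_{c,T_\theta}(X^\theta)$ is even and equals
$K_0^{T_\theta}(B_\theta)$. This group and $K_0^{T_\theta}(X^\theta)$ are free
over $\ZZ[\Mr_\theta]$. Over the fraction field they coincide, they are
spanned by the classes $\cO_\sigma\otimes L^\nu$, and the pairing
$\chi(\alpha\cdot\beta)$ between them is non-degenerate.
\end{lemma}

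\begin{proof}
Take a generic lattice vector inside $\theta$ and write it as
$\sum_{v\in\sigma}c_vv$ for each $\sigma$. In the chart of $\sigma$, the loci
$\{x_v=0\text{ if }c_v>0\}$ and $\{x_v=0\text{ if }c_v<0\}$ are the
Bia\l ynicki-Birula cells of $B_\theta$ and of $X^\theta$. They form
filtrations because $\cT$ is regular. The complement of $B_\theta$ in
$X^\theta$ is the product of $\RR$ and a compact stack, so compact supports
can be replaced by supports in $B_\theta$. The rest follows from the Thom
isomorphism on cells and localization at fixed points, as in
\cite[Chapter 5]{CG}.
\end{proof}

\subsection{Sheaves of K-Theory Spectra}

All our stacks are quotients of finite-dimensional locally compact spaces by
compact abelian Lie groups. For such a stack $S$ with a twist (a gerbe)
$\tau$, let $\mathbf K_c^\tau(S)$ be the spectrum of compactly supported
twisted K-theory. It is the K-theory of a $C^*$-algebra of type I, and a
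module over $\KU$; see \cite{FHT,TXL,LN}. A \emph{sheaf} on $Q$ or $\check Q$
means a sheaf of $\KU$-module spectra, with the usual six operations
\cite{Vo}. For $A$ locally closed, $\KU_A$ is the constant sheaf on $A$
extended by zero. For a local homeomorphism $\varpi:A\to\check Q$, we write
$\KU_A$ for $\varpi_!\KU$. We use the following standard properties.

\begin{enumerate}
\item[(K1)] Given $S\to\check Q$, the assignment
$A\mapsto\mathbf K_c^\tau(S|_A)$ on open sets is a cosheaf. By Verdier duality
\cite[Theorem 5.5.5.1]{Lu} it equals $\Gamma_c(A,\cK_S^\tau)$ for a unique
sheaf $\cK_S^\tau$, and the same formula then holds for locally closed $A$. A
closed substack $S_1$ gives a cofibre sequence
$\cK^\tau_{S\setminus S_1}\to\cK^\tau_S\to\cK^\tau_{S_1}$.
\item[(K2)] Fibre products over $\check Q$ go to tensor products of sheaves.
On stalks this is the K\"unneth theorem.
\item[(K3)] There are morphisms of sheaves given by pull-back along a proper
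map, and by integration over a complex orbifold factor. A class in $K^0(S)$
with support in a closed substack $S_1$ gives a morphism
$\cK^\tau_{S_1}\to\cK^\tau_S$ by multiplication. These operations commute with
exterior products and obey base change and the projection formula. On classes
of coherent sheaves they agree with the algebraic operations (cf.\ \cite{BFM}).
\end{enumerate}

\begin{definition}
A sheaf on $\check Q$ is {\bf constructible} if it is locally constant on
each torus orbit. A sheaf $\cF$ is {\bf null} if
$\Gamma_c(\widetilde O,\cF)=0$ for the universal cover $\widetilde O$ of each
orbit $O$.
\end{definition}

For a phase $\check X$, the sheaf $\cK_{\check X}$ is constructible, since
$\check X$ is a product over each orbit.

\begin{lemma}\label{lem:null}
If $\cF$ is null and $\cG$ is constructible, then $\Hom(\cF,\cG)=0$ and
$\Gamma_c(\check Q,\cF\otimes\cG)=0$.
\end{lemma}

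\begin{proof}
The stratification by orbits is locally a product. Hence $\cG$ is a finite
extension of sheaves $i_*\cL$, and also of sheaves $i_!\cL$, where $i$ is the
inclusion of an orbit $O$ and $\cL$ is locally constant.

By descent, $\Hom(\cF,i_*\cL)$ is the spectrum of homotopy invariants of
$\pi_1(O)$ on $\Hom_{\widetilde O}(\cF,\cL)$. On the vector space
$\widetilde O$, the sheaf $\cL$ is the $!$-pull-back of a module $E$ from a
point. So the last spectrum is $\Hom(\Gamma_c(\widetilde O,\cF),E)=0$.

Since $\widetilde O$ is contractible, the locally constant sheaves on $O$ are
generated under shifts and colimits by $\KU_{\widetilde O}$. The second claim
follows from
$\Gamma_c(O,\cF\otimes\KU_{\widetilde O})=\Gamma_c(\widetilde O,\cF)=0$.
\end{proof}

\subsection{Kernels on Toric Stacks}

Let $X$ and $X'$ be phases. A class $\kappa\in K_0^T(X\times_QX')$ gives a
topological class on $X\times X'$ with support in the fibre product. By (K3)
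it defines an operator
\[
\Phi_\kappa(\alpha)=\int_X\kappa\cdot\pr_1^*\alpha .
\]
The support is proper over $X$, and the two maps to $Q$ agree on it. So
$\Phi_\kappa$ is defined after any base change over $Q$, with any twist from
the new base, and with or without equivariance. Convolution of kernels
corresponds to composition. The transposed algebraic operator
$\Phi^t_\kappa:K_0^T(X')\to K_0^T(X)$ satisfies
$\chi(\beta\cdot\Phi_\kappa\alpha)=\chi(\Phi_\kappa^t\beta\cdot\alpha)$.

\begin{lemma}\label{lem:rigid}
The class $\kappa$ is determined by $\Phi_\kappa^t$. It is also determined by
the map $\Phi_\kappa:K^0_{c,T}(X)\to K^0_{c,T}(X')$.
\end{lemma}

\begin{proof}
The two maps determine each other by lemma \ref{lem:cells}. Suppose that
$\Phi^t_\kappa=0$, and that $\kappa$ vanishes over an invariant open set
$\Omega\ne Q$. Choose a minimal face $\theta$ with
$O_\theta\not\subset\Omega$. Then $\Omega\cup O_\theta$ is open and contains
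$Q_\theta$. Over this set, $\kappa$ comes from
$K_0^{T_\theta}(B_\theta\times B'_\theta)$. By the cell decompositions it
comes from a tensor $\sum\cF_i\otimes\cF'_i$ in
$K_0^{T_\theta}(B_\theta)\otimes_{\ZZ[\Mr_\theta]}K_0^{T_\theta}(B'_\theta)$.

Over $Q_\theta$ the transposed operator is
$\beta\mapsto\sum\chi(\beta\cdot\cF_i')\cF_i$. It vanishes, because every
coherent sheaf extends from an open substack. By lemma \ref{lem:cells} the
tensor is zero. Thus $\kappa$ vanishes over $\Omega\cup O_\theta$, and we
conclude by induction from $\Omega=\emptyset$.
\end{proof}

\subsection{Calabi--Yau Complete Intersections}\label{sec:cicy}

For $a\in(\CC^*)^\cA$ and $b\in(\CC^*)^\cB$ put
\[
f_a=\sum_{v\in\cA}a_vt^v,\quad g_b=\sum_{m\in\cB}b_mz^m,\quad
H_a=\{\re f_a\ge0\}\subset\check Q,\quad H_b=\{\re g_b\ge0\}\subset Q .
\]
Let $\cM_\cA$ be the set of $a$ such that $\sum a_vt^v\,v\neq0$ in $\Nr_\CC$
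for all $t\in\check Q\setminus\{0\}$. This is the complement of the full
discriminant of \cite{GKZ}, which is the discriminant used in \cite{H1}.
Define $\cM_\cB$ in the same way.

Suppose now that the cones come from dual nef-partitions with $k$ parts, as
in \cite{BB} and \cite[Section 2]{H1}. We then require $\cA$ to contain the
$k$ distinguished vectors $e_1,\dots,e_k$, and likewise for $\cB$. A phase is
{\bf geometric} if all its maximal simplices contain every $e_j$. In that
case $X$ is the total space of $\bigoplus_j\cO(-E_j)$ over a projective toric
stack $\PP$. The bundles $\cO(E_j)=L_{e_j}^{-1}$ are generated by global
sections. We have $g_b=\sum p_js_j$, where $p_j=x_{e_j}$ are the fibre
coordinates and $s_j\in H^0(\PP,\cO(E_j))$.

For $b\in\cM_\cB$ the function $g_b$ has no critical point with $p\ne0$. Hence
$W=\{s=0\}\subset\PP$ is a Calabi--Yau orbifold of dimension $d=n-2k$. Its
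mirror $M$ is defined in the same way by a geometric phase $\check X$ and by
$f_a$.

Write $\lambda(\cdot)$ for the Koszul class of a section of a vector bundle,
with support in its zero set. Choose Hermitian metrics on the $\cO(E_j)$, and
let $\bar p$ be the vector dual to $p$. If $\bar p=-s$, then $g_b=-|s|^2$. So
on $X|_{H_b}$ the section $s+\bar p$ vanishes exactly along $W$.

\begin{lemma}\label{lem:iota}
The map $\iota:K^*(W)\to K_c^*(X|_{H_b})$,
$\iota(\beta)=\beta\cdot\lambda(s+\bar p)$, is an isomorphism. Its inverse is
restriction to $X|_W$ followed by division by the Thom class
$\lambda(\bar p)$. The same holds for the family over a path in $\cM_\cB$.
\end{lemma}

\begin{proof}
Over $\PP\setminus W$ the stack $X|_{H_b}$ is a bundle of closed half-spaces,
so its compactly supported K-theory vanishes. Thus restriction to $X|_W$ is
an isomorphism. It takes $\iota(\beta)$ to $\beta\cdot\lambda(\bar p)$.
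\end{proof}

\section{Parallel Transport and Monodromy Formulae}\label{sec:mon}

In this section the phases are arbitrary, and no nef-partition is needed.

\subsection{The Twisted Correspondence}

Consider the open set
$\cU=\bigcup_\theta Q_\theta\times\check Q^\theta\subset Q\times\check Q$.
It consists of the pairs whose orbits correspond to orthogonal faces of $C$
and $C^\vee$, so its definition is symmetric. For stacks $V\to Q$ and
$\check V\to\check Q$, let $V\diamond\check V$ be the preimage of $\cU$ in
$V\times\check V$.

A {\bf branch} at $t\in\check Q^\theta$ is a homomorphism
$\ell:\Nr_\theta\to\RR$ with $t^v=|t^v|e^{2\pi i\ell(v)}$. The pairs
$(t,\ell)$ form the universal cover $\widetilde Q^\theta$ of
$\check Q^\theta$. Two branches, for faces $\theta$ and $\theta'$, differ on
$\theta\cap\theta'$ by some $m\in\Mr_{\theta\cap\theta'}$. This defines a
Cartier divisor $\dv z^m$ on $Q_\theta\cap Q_{\theta'}$. These divisors form a
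cocycle, so their line bundles define a $T$-equivariant twist $\tau$ on
$\cU$. Each branch trivializes $\tau$. Our sign convention is that a twisted
bundle appears in these trivializations as a collection of bundles with
\begin{equation}\label{eq:twist}
E_{\ell+m}=E_\ell\otimes\cO(-\dv z^m).
\end{equation}

For an invariant locally closed substack $V$ of a phase, define
\[
\cG_V:=\cK^\tau_{[(V\diamond\check Q)/T]},
\]
a sheaf on $\check Q$. It is constructible, with stalk
$\mathbf K_{c,T}(V|_{Q_\theta})$ along $\check O^\theta$.

We shall use the following weight decomposition. Let $T_\theta$ act trivially
on a space over $\check Q^\theta$. By (\ref{eq:twist}), the weight spaces of
one $E_\ell$ are the invariant parts of the various $E_{\ell+m}$. Taking
invariants is therefore a Morita equivalence. It identifies the twisted
$T_\theta$-equivariant K-theory of the space with the ordinary K-theory of its
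pull-back to $\widetilde Q^\theta$.

\begin{proposition}\label{prop:full}
For any two phases, every morphism $\cG_X\to\cG_{X'}$ is homotopic to
$\Phi_\kappa$ for some $\kappa\in K_0^T(X\times_QX')$.
\end{proposition}

\begin{proof}
Let $V\subset X$ be invariant, and closed in an open substack $X^\circ$. Using
supports in $X^\circ\times X'$, convolution gives a map to homotopy classes
\begin{equation}\label{eq:conv}
K_0^T(V\times_QX')\longrightarrow[\cG_V,\cG_{X'}].
\end{equation}
Let $V_1\subset V$ be closed, with complement $V_2$. The maps (\ref{eq:conv})
for $V_1,V,V_2$ send the localization sequence, which is right exact, to the
exact sequence
$[\cG_{V_1},\cG_{X'}]\to[\cG_V,\cG_{X'}]\to[\cG_{V_2},\cG_{X'}]$.
So surjectivity for $V_1$ and $V_2$ implies surjectivity for $V$. By lemma
\ref{lem:cells} we may assume that $V=O_\theta\times[\CC^e/\Gamma_\sigma]$.

Choose characters $\zeta$ of $U(1)^\sigma$ which represent the characters of
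$\Gamma_\sigma$. The Thom isomorphism and the weight decomposition give
\[
\cG_V\cong\bigoplus_\zeta\KU_{\widetilde Q^\theta}[-\dim_\CC O_\theta].
\]
The summand $\zeta$ is generated by the product $u_\zeta$ of $\zeta$ and the
Thom class. A morphism from $\KU_{\widetilde Q^\theta}$ is a section over
$\widetilde Q^\theta$. This space is the product of a vector space and an
affine toric variety, and the latter contracts to its fixed point along
orbits. Hence the sections of a constructible sheaf over
$\widetilde Q^\theta$ equal its stalk at a point of $\check O^\theta$.

Thus a morphism $\cG_V\to\cG_{X'}$ is determined by the images of the
$u_\zeta$ in that stalk. These are classes
$\cF_\zeta\in K^0_{c,T_\theta}(X'^{\,\theta})=K_0^{T_\theta}(B'_\theta)$. The
kernel $\sum_\zeta\zeta^{-1}\boxtimes\cF_\zeta$ on
$O_\theta\times[\CC^e/\Gamma_\sigma]\times B'_\theta$ sends $u_\zeta$ to
$\cF_\zeta$, by orthogonality of the characters of $\Gamma_\sigma$.
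\end{proof}

Next we compare $\tau$ with its mirror version $\check\tau$. Let $\cP$ be the
Poincar\'e bundle on $T\times\check T$ with its standard connection. At
$(\alpha,\beta)$, its holonomies along the loops $v\in\Nr$ and $m\in\Mr$ are
$e^{2\pi i\langle\beta,v\rangle}$ and $e^{-2\pi i\langle m,\alpha\rangle}$.

In polar coordinates, $Q\times\check Q$ is a quotient of
$(C^\vee\times T)\times(C\times\check T)$. Over a point of $\cU$ the collapsed
torus is $T_\theta\times\check T_{\theta'}$ with $\theta\perp\theta'$, so the
connection is flat along it. Branches $\ell$ and $\check\ell$ are logarithms of
its holonomies. Correcting the connection by them, we lift the action of this
torus to $\cP$. The lifts are compatible with passage to smaller faces.
Therefore $\cP$ descends to a line bundle $\cP_{\ell,\check\ell}$ near the
given point of $\cU$.

Changing $\ell$ by $m$ and $\check\ell$ by $v$ changes the lifted action by a
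character. It twists $\cP_{\ell,\check\ell}$ by
$\cO(\dv z^m-\dv t^v)^{\pm1}$, with a fixed exponent. Replacing $\cP$ by its
inverse if necessary, we find that tensoring with $\cP$ is a non-equivariant
isomorphism $\tau\cong\check\tau$. For invariant locally closed substacks
$V\subset X$ and $\check V\subset\check X$, define
\[
\mathsf T:\ K^{\tau+*}_{c,T}(V\diamond\check V)\to
K_c^{\tau+*}(V\diamond\check V)\xrightarrow{\ \otimes\cP\ }
K_c^{\check\tau+*}(V\diamond\check V)\to
K^{\check\tau+*-n}_{c,\check T}(V\diamond\check V).
\]
The first map forgets equivariance. The last one is induction: write
$K_c(S)=K_{c,\check T}(\check T\times S)$ and integrate over $\check T$.

\begin{proposition}\label{prop:T}
The map $\mathsf T$ is an isomorphism. It commutes with convolution by
equivariant kernels in either variable.
\end{proposition}

\begin{proof}
The bundle $\cP$ is pulled back from $\cU$. Forgetting and induction commute
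with the equivariant operations in (K3). This gives the second claim.

For the first claim, the five lemma allows us to assume that $V$ and
$\check V$ are the orbits of simplices $I\subset\cA$ and $J\subset\cB$. Unless
$I\perp J$, the stack $V\diamond\check V$ is empty. If $I\perp J$, it is
$[T/U(1)^I]\times[\check T/U(1)^J]$ times a vector space. On this stack,
$\tau$, $\check\tau$ and $\cP$ are obtained by the above recipes from the
complex of lattices
\[
\ZZ^I\longrightarrow\Nr\longrightarrow(\ZZ^J)^* .
\]
The first arrow is injective and the second has finite cokernel. So the
complex is a direct sum of complexes with $\Nr=\ZZ$ of the three kinds below.
By the K\"unneth formula it suffices to treat these.

(a) $0\to\ZZ\to0$. Here $\mathsf T$ is the Fourier--Mukai transform between
dual circles. It exchanges the generators of $K^0$ and $K^1$ up to sign.

(b) $\ZZ\xrightarrow{\,c\,}\ZZ\to0$. By the weight decomposition, the source is
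the K-theory of $\{(\beta,\ell)\in\RR/\ZZ\times\RR:\ell\equiv c\beta\}$, a
union of $c$ lines. A basis is given by the point $\beta=0$, with the branch
$\ell=0$ and the weights $0,\dots,c-1$. At this point $\cP$ is trivial. So the
images are, up to sign, the $c$ characters in the target $K^0(B\mu_c)$.

(c) $0\to\ZZ\xrightarrow{\,c\,}\ZZ$. The source is $K^0(B\mu_c)$, and the
target is the K-theory of the $c$ lines $\{(\alpha,\check\ell)\}$. A character
$\zeta$ goes to the family of Dirac operators on the $U(1)$-invariant sections
of $\zeta\otimes\cP$ over the circle $\check T$. Such sections exist only if
$\mu_c$ acts trivially on the fibre. This happens on exactly one line, a
different one for each $\zeta$. On that line the sections form a space of
dimension one, and the operator is multiplication by a non-constant affine
function of $\check\ell$. This family is a generator of $K^1_c(\RR)$.
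\end{proof}

\subsection{The Limit Points}\label{sec:limit}

For $t\in\check Q\setminus\{0\}$ write
\[
\rho=\sum_v|a_vt^v|,\qquad a_vt^v=\rho\,r_v\,e^{2\pi i\varphi_v},\qquad
r_v\ge0 .
\]
Fix $\epsilon>0$, sufficiently small in terms of $\cA$. The constants implied
by $O(\epsilon)$ depend only on $\cA$.

Let $\cS$ be the regular subdivision defined by heights $\omega\in\RR^\cA$. We
regard its cells as subsets of $\cA$. If $I\subset\cA$ lies in no cell, write
$\sum_{v\in I}v=\sum c_vv$ with $c\ge0$ supported on a cell, and put
$l_I=\mathbf 1_I-c\in\LL_\RR$. Then $\langle\omega,l_I\rangle>0$, and
$\prod_{v\in I}r_v=|a|^{l_I}\prod r_v^{c_v}\le|a|^{l_I}$. We say that $a$ is
{\bf close to} $\cS$ if $|a|^{l_I}<\epsilon^{|I|}$ for all such $I$. This
condition is convex in $\log|a|$, and it holds if $-\log|a|=R\omega+O(1)$ with
$R$ large. It implies that
\begin{equation}\label{eq:dom}
\{v:r_v(t)\ge\epsilon\}\ \text{ lies in a cell of $\cS$, for every $t\ne0$.}
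\end{equation}
A {\bf base point} for a phase $X$ is a point $a$ close to its triangulation
$\cT$, together with a choice of $\vartheta\in\RR^\cA$ such that
$a_v=|a_v|e^{2\pi i\vartheta_v}$.

Fix a base point. The moment map $t\mapsto\sum|a_vt^v|\,v$ identifies
$\check Q/\check T$ with $C$. It identifies $\check O^\theta$ with the product
of the relative interior $\theta^\circ$ and a compact torus
\cite[Section 4.2]{Fu}. Write
\[
\sum r_vv=\sum\mu_vv,
\]
where $\mu\ge0$ is supported on a simplex of $\cT$. The coordinates $\mu_v$ are
Lipschitz functions on $C$, so (\ref{eq:dom}) gives $\mu_v=r_v+O(\epsilon)$.
The vertices of a simplex are linearly independent. Hence there is a constant
$c_0>0$, depending only on $\cA$, such that
\begin{equation}\label{eq:grad}
\Big|\sum r_ve^{2\pi i\varphi_v}v\Big|\ge c_0 .
\end{equation}
In particular $a\in\cM_\cA$. Define open sets $P_v\supset\Omega_v$ in
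$\check Q\setminus\{0\}$, and a closed set $\Lambda$, by
\[
P_v=\{\mu_v>0\},\qquad \Omega_v=P_v\cap\{\varphi_v\notin\ZZ\},\qquad
\Lambda=\check Q\setminus\bigcup_v\Omega_v .
\]

\begin{lemma}\label{lem:trop}
We have $\Lambda\subset H_a$. For each orbit $O$, the inclusion
$O\setminus H_a\subset O\setminus\Lambda$ is a weak homotopy equivalence.
\end{lemma}

\begin{proof}
The origin lies in both sets, so let $O=\check O^\theta$ with $\theta\ne0$. Put
\[
u=\sum r_v\cos2\pi\varphi_v=\re f_a/\rho,\qquad
u'=\sum\mu_v\cos2\pi\varphi_v .
\]
Then $|u-u'|<\delta$ for some $\delta=O(\epsilon)$, and so
\begin{equation}\label{eq:chain}
\{u<-2\delta\}\subset\{u'<-\delta\}\subset\{u<0\}\subset\{u'<1\}.
\end{equation}
The last two sets are $O\setminus H_a$ and $O\setminus\Lambda$. It suffices to
show that both composites of two consecutive inclusions are equivalences.

Give $O$ the complete flat metric in logarithmic coordinates. By
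(\ref{eq:grad}) we have $|du|\ge c_0-|u|\max_v|v|$. This is bounded away from
zero where $|u|\le3\delta$. The gradient flow of $u$ then shows that
$\{u<-2\delta\}\subset\{u<0\}$ is an equivalence.

For $-1<c\le1$ put $\Omega(c)=\bigcup_v\{\mu_v>0,\ \cos2\pi\varphi_v<c\}$. It
contains $\{u'<c\}$, and $\Omega(1)=\{u'<1\}$. Keep the angles fixed and
multiply each coordinate $\rho\mu_v$ by $1+s\max(0,c-\cos2\pi\varphi_v)$, for
$s\ge0$. This homotopy preserves $\Omega(c)$ and $\{u'<c\}$. It moves each
compact subset of the first set into the second. So
$\{u'<c\}\subset\Omega(c)$ is an equivalence.

Finally, compare $\Omega(c)$ with $\Omega(1)$ by means of their defining
covers. The intersection indexed by $I$ is empty unless $I$ is a simplex in
$\theta$. In that case $(\varphi_v)_{v\in I}$ is a fibration of the compact
torus over $(\RR/\ZZ)^I$, and the two intersections lie over two nested open
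boxes. Hence $\Omega(c)\subset\Omega(1)$ is an equivalence. Now take
$c=-\delta$.
\end{proof}

\begin{thm}\label{thm:eta}
A base point for $X$ determines a morphism $\eta_a:\KU_{H_a}\to\cG_X[n]$ whose
cone is null.
\end{thm}

\begin{proof}
The set $\CC^\cA\diamond\check Q$ is defined by $(x_v,t^v)\ne(0,0)$ for all $v$.
On it, $\tau$ is the sum of the twists $\tau_v$ pulled back from the case $n=1$
by the maps $(x_v,t^v)$. Let $\cG_v$ be the sheaf on $\check Q$ attached to the
$U(1)$-space
\[
V_v=\{(x_v,t):x_v\ne0\ \text{ or }\ t\in P_v\}
\]
with the twist $\tau_v$. Let $\widetilde P_v\to P_v$ be the cover given by the
branches $\ell_v$ of $\arg(t^v)/2\pi$. The part $x_v\ne0$ contributes
$\KU[-1]$ to $\cG_v$. The part $x_v=0$ contributes $\KU_{\widetilde P_v}$, by
the weight decomposition. The connecting morphism is obtained by base change
from the case $n=1$, where the cover is contractible, so it is determined by a
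stalk. There it is the augmentation $R(U(1))\to K^1_{c,U(1)}(\CC^*)=\ZZ$. Thus
\[
\cG_v[1]=\cone(\KU_{\widetilde P_v}\to\KU).
\]

Embed $\Omega_v$ in $\widetilde P_v$ by the branch with
$-1<\vartheta_v+\ell_v<0$. This gives a morphism from
$\cone(\KU_{\Omega_v}\to\KU)$ to $\cG_v[1]$. The support of $\mu(t)$ is always a
simplex of $\cT$. So the fibre product of the $V_v$ over $\check Q$ is open in
$U\diamond\check Q$. Using (K2) and (\ref{eq:cox}), define $\eta_a$ as the
composite
\begin{equation}\label{eq:eta}
\KU_{H_a}\to\KU_\Lambda=\bigotimes_v\cone(\KU_{\Omega_v}\to\KU)\to
\bigotimes_v\cG_v[1]\to\cG_X[n].
\end{equation}

For a parallelizable manifold, compactly supported K-theory is K-homology up
to a shift. So an open embedding of such manifolds which is a weak homotopy
equivalence induces an isomorphism on $K_c^*$, also after pull-back to a
covering. By lemma \ref{lem:trop}, the first arrow in (\ref{eq:eta}) has null
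cone.

The other two arrows respect finite filtrations indexed by the subsets
$I\subset\cA$. On the last two terms this is the filtration by the orbits
$\{x_v=0\Leftrightarrow v\in I\}$. Only $I\in\cT$ contribute. Up to a shift,
the maps of graded pieces are induced by the open embeddings
\[
\bigcap_{v\in I}\Omega_v\ \subset\ \widetilde P_I\ \subset\ \widetilde Q_I .
\]
Here $\widetilde Q_I$ is the $\ZZ^I$-cover of $\{t^v\ne0,\ v\in I\}$ given by
the branches $\ell_v$, and $\widetilde P_I$ is its part over
$\bigcap_{v\in I}P_v$.

Over $\check O^\theta$ all three sets are empty unless $I\subset\theta$. If
$I\subset\theta$, the first embedding is the inclusion of the part over an open
cube into a fibre bundle over $\RR^I$. The second is the product of an identity
map with the inclusion $\mathrm{star}(I)\cap\theta^\circ\subset\theta^\circ$.
The open star of $I$ in $\theta$ is contractible. It stays contractible when
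the boundary of $\theta$ is removed, because it is a manifold with boundary.
So both embeddings are homotopy equivalences, and both arrows have null cone.
\end{proof}

\subsection{Transport along an Arbitrary Path}

Let $\gamma=(a(s))_{0\le s\le1}$ be a piecewise smooth path in $\cM_\cA$. Let
$H_\gamma\subset[0,1]\times\check Q$ be the union of the $H_{a(s)}$, and let
$\cK_\gamma$ be the direct image of $\KU_{H_\gamma}$ on $\check Q$. We claim
that the restrictions $\mathrm{res}_s:\cK_\gamma\to\KU_{H_{a(s)}}$ have null
cones.

To see this, put $w=\re f_{a(s)}$ on an orbit other than the origin. By
homogeneity, compactness and the definition of $\cM_\cA$, there are positive
constants $c,c'$ with
\[
|\nabla w|=\Big|\sum a_vt^vv\Big|\ge c\sum|t^v|,\qquad
|\partial_sw|\le c'\sum|t^v| .
\]
So the vector field $-\partial_sw\,\nabla w/|\nabla w|^2$ is bounded in the flat
metric. Its flow trivializes the family $H_{a(s)}$ on the orbit and on its
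universal cover. This proves the claim.

By lemma \ref{lem:null}, the formula
$\gamma_*=\mathrm{res}_1\circ\mathrm{res}_0^{-1}$ now defines parallel
transport on $K_c^*(\check X|_{H_a})$ for every phase $\check X$. For a
geometric phase it is the usual transport on $K^*(M)$, by lemma
\ref{lem:iota}.

The same formula defines transport on $K_c^*(\widetilde H_a)$, where
$\widetilde H_a$ is the preimage of $H_a$ in the universal cover of the dense
orbit. By Poincar\'e duality this is the group of cycles with boundary in
$\{\re f_a<0\}$. Such cycles give the exponential integrals that solve the GKZ
system. At a base point, the tautological branch on the universal cover and
theorem \ref{thm:eta} give an isomorphism
\begin{equation}\label{eq:equiv}
K_c^n(\widetilde H_a)\cong K^0_{c,T}(X).
\end{equation}
By (\ref{eq:twist}) it takes deck transformations to characters of $T$.

\begin{thm}\label{thm:path}
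Let $\gamma$ be a path in $\cM_\cA$ from a base point $a$ for $X$ to a base
point $a'$ for $X'$. There is a unique $\kappa_\gamma\in K_0^T(X\times_QX')$
such that
\begin{equation}\label{eq:path}
\Phi_{\kappa_\gamma}\circ\eta_a\circ\mathrm{res}_0\simeq
\eta_{a'}\circ\mathrm{res}_1 .
\end{equation}
It is the only class that induces $\gamma_*$ under (\ref{eq:equiv}). It depends
only on the homotopy class of $\gamma$, and composition of paths corresponds to
convolution.
\end{thm}

\begin{proof}
The morphism $\eta_a\circ\mathrm{res}_0:\cK_\gamma\to\cG_X[n]$ has null cone,
and $\cG_{X'}$ is constructible. By lemma \ref{lem:null}, the morphism
$\eta_{a'}\circ\mathrm{res}_1$ factors through it. Proposition \ref{prop:full}
gives $\kappa_\gamma$. Any solution of (\ref{eq:path}) induces $\gamma_*$ under
(\ref{eq:equiv}). The remaining claims therefore follow from lemma
\ref{lem:rigid}.
\end{proof}

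\subsection{The Edges of the Secondary Polytope}\label{sec:edge}

Let $\cT$ and $\cT'$ be joined by an edge $F$, and let $X$ and $X'$ be their
phases. We recall the description of \cite[Chapter 7]{GKZ}. The two
triangulations differ by a modification along a circuit. Let $h\in\LL$ be its
primitive relation, and put
\[
I_\pm=\{v:\pm h_v>0\},\qquad q=\sum_{v\in I_+}h_v=-\sum_{v\in I_-}h_v .
\]
We choose the sign of $h$ so that $I_+\notin\cT$ and $I_-\notin\cT'$. Each cell
of the subdivision $\cS(F)$ is either a simplex or has $h$ as its only
relation, up to a multiple.

Let $S=\bigcap_{v\in I_-}D_v\subset X$. Forgetting the coordinates $x_v$ with
$v\in I_+$, and dividing $G$ by the one-parameter subgroup $h$, gives a
morphism $\pi:S\to Z_S$ of smooth toric stacks. It is a bundle of weighted
projective stacks with weights $h_v$, $v\in I_+$. The bundle $L^\nu$ has degree
$\langle h,\nu\rangle$ on its fibres.

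We shall compute kernels by following explicit cycles. Through the moment map,
the universal cover of the dense orbit is $C^\circ\times\Mr_\RR$. Given
$\vartheta$, the angles lift to real functions
$\varphi_v=\vartheta_v+\langle\beta,v\rangle$, where $\beta\in\Mr_\RR$. Fix
$c_1$ with $0\le c_1<1/4$ and $c_1\ge(q-1)/4q$ for all edges.

\begin{definition}
For $\nu\in\ZZ^\cA$, a {\bf $\nu$-section} is the graph of a continuous map
$C^\circ\to\Mr_\RR$ on which $|\varphi_v-\nu_v|\le c_1$ whenever
$r_v\ge\epsilon$.
\end{definition}

On a $\nu$-section we have $\re f_a/\rho\ge\cos2\pi c_1-O(\epsilon)>0$, so the
section is a closed subset of $\widetilde H_a$. Fix an orientation of
$\Nr_\RR$. Restriction to the section then defines a functional
$K_c^n(\widetilde H_a)\to K_c^n(C^\circ)=\ZZ$.

\begin{proposition}\label{prop:sec}
At a base point, the isomorphism (\ref{eq:equiv}) takes the functional of any
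$\nu$-section to $\alpha\mapsto\chi(L^\nu\cdot\alpha)^T$, where $(\cdot)^T$ is
the coefficient of the trivial character.
\end{proposition}

\begin{proof}
Choose a smooth function $\psi:[-\frac12,\frac12]\to[1,n]$ which equals $1$ on
$[-\frac14,\frac14]$ and $n$ at the end points. Let $\sigma$ be a maximal
simplex and $j\in\ZZ^\sigma$. Over the interior of $\sigma$, the functions
$(\rho\mu_v,\varphi_v)_{v\in\sigma}$ are coordinates. Consider the disc
\[
|\varphi_v-j_v|\le\tfrac12,\qquad \rho\mu_v=\psi(\varphi_v-j_v)
\qquad(v\in\sigma).
\]
On it $\mu_v\ge n^{-2}$, and so $r_v\ge\epsilon$, for all $v\in\sigma$. On its
boundary $\sum\mu_v\cos2\pi\varphi_v\le-n^{-2}$, and so $\re f_a<0$. Hence the
Thom class of the disc, co-oriented by $\Nr_\RR$, restricts to a class
$\delta_{\sigma,j}\in K_c^n(\widetilde H_a)$.

A $\nu$-section misses the disc unless $\nu|_\sigma=j$. In that case it meets
the disc only where $\psi=1$, in one point and with intersection number one.
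So its functional takes the value $1$ on $\delta_{\sigma,j}$ if
$\nu|_\sigma=j$, and $0$ otherwise.

We claim that $\delta_{\sigma,j}$ corresponds to $\cO_\sigma\otimes L^{-j}$. Its
restriction to the preimage of $\Lambda$ is the generator for the open cell
$\{\varphi_v=j_v,\ v\in\sigma\}$ over the interior of $\sigma$. There
(\ref{eq:eta}) is a product of maps in one variable. A factor with
$v\notin\sigma$ gives the generator of $K^1_{c,U(1)}(\CC^*)$. For $v\in\sigma$,
formula (\ref{eq:twist}) shows that the class of the strip $i-1<\varphi_v<i$
goes to the character $L_v^{-i}$ at $x_v=0$. The class of the line
$\varphi_v=j_v$ has as coboundary the difference of the two adjacent strips.
So it goes to the class in $K^0_{c,U(1)}(\CC)$ whose restriction to the origin
is $\pm L_v^{-j_v}(1-L_v^{-1})$. This class is $\pm\cO_0\otimes L_v^{-j_v}$.

The product is therefore $\pm\cO_\sigma\otimes L^{-j}$. Up to a fixed factor,
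the sign compares an orientation of $\RR^\cA$ with the one given by
$\RR^\sigma\cong\Nr_\RR$ and $\LL_\RR\cong\RR^{\cA\setminus\sigma}$. The latter
is the orientation given by the exact sequence
$0\to\LL_\RR\to\RR^\cA\to\Nr_\RR\to0$. So the sign is independent of $\sigma$
and $\cT$. We orient $\LL_\RR$ in (\ref{eq:cox}), once and for all, to make it
positive. This proves the claim.

The two functionals thus agree on all the $\delta_{\sigma,j}$. The translates of
a section by $\Mr$ form a locally finite family. So each functional is the
constant term of a $\ZZ[\Mr]$-linear map to $\ZZ[\Mr]$. By lemma
\ref{lem:cells} these two maps agree on a submodule of full rank, and hence
they are equal.
\end{proof}

Now let $(a(s),\vartheta(s))$ be a path in $\cM_\cA$ between base points which
stays close to a subdivision $\cS$. Suppose that for each cell there is a
continuous $\beta(s)\in\Mr_\RR$ with $|\varphi_v-\nu_v|\le c_1$ for all $v$ in
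the cell. By (\ref{eq:dom}), the open sets
$\{r_v<\epsilon\text{ for all $v$ outside the cell}\}$ cover
$[0,1]\times C^\circ$. The inequalities are convex in $\beta$. So a partition
of unity gives a continuous family of $\nu$-sections, whose functionals are
invariant under transport. Proposition \ref{prop:sec} and lemma
\ref{lem:cells} then give
\begin{equation}\label{eq:persist}
\Phi^t_{\kappa_\gamma}(L^\nu)=L^\nu .
\end{equation}
For a simplex we can solve $\varphi_v=\nu_v$ exactly. Hence the straight
segment in $(\log|a|,\vartheta)$ between two base points of one phase has the
kernel $[\cO_\Delta]$. We use such segments to change base points.

We can now describe the loop of the edge. Let $\omega$ define $\cS(F)$, and
choose $\omega'$ with $\langle\omega',h\rangle=1$. A {\bf crossing} is a path
\[
-\log|a(s)|=R\omega-s\omega',\quad |s|\le s_0,\qquad
\vartheta\ \text{constant},\quad
\langle h,\vartheta\rangle\in\tfrac{q-1}2+\ZZ,
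\]
where $R\gg s_0\gg0$. It stays close to $\cS(F)$, and runs from a base point
for $X$ to one for $X'$.

A crossing lies in $\cM_\cA$ for large $R$. If not, there would be relations
$(a_vt^v/\rho)_v\in\LL_\CC$ for a sequence $R\to\infty$. A limit of these is a
non-zero relation supported on a cell, hence a multiple of $h$. So $a^h$ would
tend to $x_F:=\prod h_v^{h_v}$. This is impossible, since $x_F$ has sign
$(-1)^q$ and $a^h$ has the opposite sign.

Let $\gamma_F$ be the loop which crosses to $X'$ with
$\langle h,\vartheta\rangle=(q-1)/2$ and crosses back with
$\langle h,\vartheta\rangle=(q+1)/2$, the ends being joined by straight
segments. It runs alongside the rational curve of $F$, and the coordinate
$a^h$ goes once counterclockwise around the discriminant point $x_F$. This is
the loop of \cite{H1}. There it is specified up to a change of the phases of
the coordinates, which $\vartheta$ fixes.

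\begin{thm}\label{thm:edge}
The loop on which $a_v$ turns once counterclockwise has the kernel
$[\cO_\Delta\otimes L_v]$. The loop $\gamma_F$ has the kernel
\begin{equation}\label{eq:edge}
[\cO_\Delta]-[\cO_{S\times_{Z_S}S}]\cdot\pr_2^*\prod_{v\in I_-}(-L_v).
\end{equation}
\end{thm}

\begin{proof}
Along the first loop $\vartheta_v$ increases by one. A $\nu$-section for the
new $\vartheta$ is a $(\nu-\mathbf 1_v)$-section for the old one. So the
transposed operator sends $L^\nu L_v^{-1}$ to $L^\nu$, and lemma
\ref{lem:rigid} applies.

Next consider a crossing, and a cell containing the circuit. The equations
$\varphi_v-\nu_v=\xi_v$ on this cell can be solved for $\beta$ exactly when
$\langle h,\xi\rangle=\langle h,\vartheta-\nu\rangle$. Take
$\xi_v=\operatorname{sign}(h_v)\langle h,\vartheta-\nu\rangle/2q$. It follows
that (\ref{eq:persist}) holds, in either direction, whenever
\begin{equation}\label{eq:window}
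|\langle h,\nu-\vartheta\rangle|\le(q-1)/2 .
\end{equation}
On the outward crossing of $\gamma_F$ this means
$0\le\langle h,\nu\rangle\le q-1$. On the return it means
$1\le\langle h,\nu\rangle\le q$.

Let $\Phi^t$ be the transposed operator of $\gamma_F$. It fixes $L^\nu$ for
$0<\langle h,\nu\rangle<q$. Suppose that $\langle h,\nu\rangle=q$. On $X'$ we
have $\prod_{I_-}(1-L_v)=0$, so there $L^\nu$ equals
$L^\nu-L^\nu\prod_{I_-}(1-L_v)$. This is a combination of line bundles of
degrees between $0$ and $q-1$. Hence on $X$
\[
\Phi^t(L^\nu)=L^\nu-L^\nu\prod_{v\in I_-}(1-L_v).
\]

The transposed operator of (\ref{eq:edge}) is
$\beta\mapsto\beta-i_*\pi^*\pi_*i^*\big(\beta\prod_{I_-}(-L_v)\big)$, where
$i:S\to X$ is the inclusion. The functor $\pi^*\pi_*$ kills line bundles of
degree strictly between $-q$ and $0$, and fixes those of degree $0$. Also
$[i_*\cO_S]=\prod_{I_-}(1-L_v^{-1})$. So the two operators agree on $L^\nu$ for
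$1\le\langle h,\nu\rangle\le q$. These bundles generate $K_0^T(X)$, because of
the relation $\prod_{I_+}(1-L_v)=0$. Lemma \ref{lem:rigid} ends the proof.
\end{proof}

\section{Fourier--Mukai Functors and Monodromy}\label{sec:fm}

\subsection{The Mirror Map for Arbitrary Phases}

Let $a$ be a base point for a phase $X$, and $b$ a base point for a phase
$\check X$. Tensor $\eta_a$ with $\cK_{\check X}$, and its mirror version
$\check\eta_b$ with $\cK_X$, and take compactly supported sections. By theorem
\ref{thm:eta}, lemma \ref{lem:null} and (K2), we obtain the two outer
isomorphisms in
\begin{equation}\label{eq:mir}
K_c^*(\check X|_{H_a})\xrightarrow{\ \eta_a\ }
K_{c,T}^{\tau+*+n}(X\diamond\check X)\xrightarrow{\ \mathsf T\ }
K_{c,\check T}^{\check\tau+*}(X\diamond\check X)
\xleftarrow{\ \check\eta_b\ }K_c^{*-n}(X|_{H_b}).
\end{equation}
Put $\Mir=\check\eta_b^{-1}\circ\mathsf T\circ\eta_a$.

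\begin{thm}\label{thm:lg}
The map $\Mir$ is an isomorphism. Let $\gamma$ be a path in $\cM_\cA$ from $a$
to a base point for any phase $X'$, with corresponding isomorphism $\Mir'$.
Then
\[
\Mir'\circ\gamma_*=\Phi_{\kappa_\gamma}\circ\Mir .
\]
The inverse of $\Mir$ has the same property for paths in $\cM_\cB$.
\end{thm}

\begin{proof}
The first claim follows from proposition \ref{prop:T}. Tensoring
(\ref{eq:path}) with $\cK_{\check X}$ shows that the first arrow of
(\ref{eq:mir}) takes $\gamma_*$ to convolution with $\kappa_\gamma$ in the
variable $X$. This commutes with $\mathsf T$, by proposition \ref{prop:T}. On
the last two groups it is induced by the morphism of sheaves
$\Phi_{\kappa_\gamma}:\cK_X\to\cK_{X'}$. It commutes with $\check\eta_b$, which
acts on the other tensor factor. For a path in $\cM_\cB$, read (\ref{eq:mir})
from right to left.
\end{proof}

\subsection{Kernels on the Complete Intersection}

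From now on $X$ and $\check X$ are geometric, and we use the notation of
section \ref{sec:cicy}. We first describe generators of $K_0(X\times_QX)$.

Since $\cO(E_j)$ is generated by global sections, the condition $p_j\ne0$
depends only on the image of a point in $Q$. For $J\subset\{1,\dots,k\}$,
consider the locus in $Q$ where $p_j\ne0$ exactly for $j\in J$. It is a
principal $(\CC^*)^J$-bundle over a projective variety $\PP_J$. For $j\in J$,
the bundle $\cO(E_j)$ and its section $s_j$ are pulled back under the induced
map $\PP\to\PP_J$.

Let $R_J$ be the total space of $\bigoplus_{j\in J}\cO(-E_j)$ over
$\PP\times_{\PP_J}\PP$. It is closed in $X\times_QX$. The open parts of the
$R_J$ where no fibre coordinate vanishes stratify $X\times_QX$. By the
localization sequence and homotopy invariance, $K_0(X\times_QX)$ is generated
by the classes
\begin{equation}\label{eq:gen}
\kappa(J,\cF)=[\cF_{R_J}]\cdot\pr_2^*\prod_{j\notin J}(-L_{e_j}).
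\end{equation}
Here $\cF$ is a coherent sheaf on $\PP\times_{\PP_J}\PP$, and $\cF_{R_J}$ is its
pull-back to $R_J$.

Regard $\cF$ as a sheaf on $\PP\times\PP$. Take its derived restriction to
$\PP\times W$, and tensor it with the Koszul complex of the sections
$\pr_1^*s_j$, $j\notin J$. The result has cohomology supported on $W\times W$.
By d\'evissage, its class is the direct image of the class of a complex
$\cE(J,\cF)\in\Der(W\times W)$.

\begin{lemma}\label{lem:knorrer}
We have $\Phi_{\kappa(J,\cF)}\circ\iota=\iota\circ\Phi_{\cE(J,\cF)}$ on
$K^*(W)$.
\end{lemma}

\begin{proof}
Use superscripts for the two factors, and let $J'$ be the complement of $J$.
Passing to the adjoint of a two-term complex gives
$-L_{e_j}\lambda(p_j)=\lambda(\bar p_j)$. So, as classes with support,
\[
\kappa(J,\cF)=[\cF]\cdot\lambda(p^1_J-p^2_J)\cdot\lambda(p^1_{J'})\cdot
\lambda(\bar p^2_{J'}).
\]
Multiply by $\iota\beta=\beta\cdot\lambda(s^1+\bar p^1)$, and restrict the
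second variable to $X|_W$. On the support of $\cF$ we then have
$s^1_J=s^2_J=0$. Integration over the fibres $p^1$ sets $p_J^1=p_J^2$ and
$p^1_{J'}=0$. It turns $\lambda(s^1+\bar p^1)$ into
$\lambda(\bar p^2_J)\lambda(s^1_{J'})$. Therefore
\[
\big(\Phi_{\kappa(J,\cF)}\iota\beta\big)\big|_{X|_W}=
\lambda(\bar p^2)\cdot\int_\PP\beta\cdot[\cF]|_{\PP\times W}\cdot
\lambda(s^1_{J'})=\lambda(\bar p^2)\cdot\int_W\beta\cdot[\cE(J,\cF)] .
\]
The claim follows from lemma \ref{lem:iota}.
\end{proof}

We now recall Horja's kernel for an edge $F$ at the vertex $\cT$. The set $I_+$
is a minimal non-face of $\cT$, so it contains no $e_j$. Write
$I_-=I'_-\sqcup I''_-$, where $I''_-$ consists of the $e_j$ in $I_-$. Let
$J=\{j:e_j\notin I_-\}$, and put
\[
E_0=\bigcap_{v\in I'_-}D_v\subset\PP,\qquad E=W\cap E_0,\qquad
\cL=\bigotimes_{v\in I'_-}L_v .
\]
The map $\pi$ restricts to a bundle $E_0\to Z_0$. For $j\in J$ the bundle
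$\cO(E_j)$ has degree zero on its fibres, so it descends to $Z_0$, together
with $s_j$. The stack $S\times_{Z_S}S$ is the total space of
$\bigoplus_{j\in J}\cO(-E_j)$ over $E_0\times_{Z_0}E_0$.

The locus $Y=E\times_{Z_0}E$ is cut out in $E_0\times_{Z_0}E_0$ by all the
$\pr_2^*s_j$, and by the $\pr_1^*s_j$ with $j\notin J$. The complex of
\cite[Definition 4.2]{H1} has the class
\begin{equation}\label{eq:horja}
[\cE^\bullet(F)]=[\cO_\Delta]-(-1)^{|I'_-|}\,[\pr_2^*\cL\otimes\cO_Y].
\end{equation}
We read $\cO_Y$ as the Koszul complex of these equations, so that
(\ref{eq:horja}) is defined in all cases. It is the structure sheaf used in
\cite{H1} when $Y$ is a complete intersection, as in
\cite[Proposition 4.17]{H1}, and the stacks have trivial stabilizers along $E$
and its image.

\subsection{The General Case}

\begin{thm}\label{thm:main}
Let $W$ and $M$ be the Calabi--Yau orbifolds of dimension $d$ given by dual
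nef-partitions, geometric phases $X$ and $\check X$, and base points $a$ and
$b$. There is an isomorphism of integral topological K-groups
\[
\Mir:K^*(M)\longrightarrow K^{*+d}(W)
\]
with the following properties.
\begin{enumerate}
\item For every $\gamma\in\pi_1(\cM_\cA,a)$ there is a kernel
$\cE(\gamma)\in\Der(W\times W)$ such that
\[
\Mir\circ\gamma_*=\Phi_{\cE(\gamma)}\circ\Mir .
\]
It is obtained from $\kappa_\gamma$, and $\gamma\mapsto\kappa_\gamma$ is a
homomorphism to the units of the convolution ring $K_0^T(X\times_QX)$.
\item For the loop on which $a_v$ turns once, one can take
$\cE(\gamma)=\cO_\Delta\otimes L_v$. For every edge $F$ of the secondary
polytope at the vertex of $X$, one can take $\cE(\gamma_F)=\cE^\bullet(F)$.
\item The inverse of $\Mir$ has properties 1 and 2 for loops in $\cM_\cB$ and
kernels in $\Der(M\times M)$.
\end{enumerate}
\end{thm}

\begin{proof}
Combine theorem \ref{thm:lg} with lemma \ref{lem:iota}, and note that
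$n\equiv d\pmod2$. The monodromy of $\gamma$ becomes
$\iota^{-1}\Phi_{\kappa_\gamma}\iota$. Write the non-equivariant class of
$\kappa_\gamma$ as an integral combination of the classes (\ref{eq:gen}). Let
$\cE(\gamma)$ be the corresponding direct sum of shifts of the complexes
$\cE(J,\cF)$. Lemma \ref{lem:knorrer} and theorem \ref{thm:path} give part 1.

For part 2 we use theorem \ref{thm:edge}. Multiplication by $L_v$ commutes with
$\iota$. The class (\ref{eq:edge}) equals
\[
[\cO_\Delta]-(-1)^{|I'_-|}\kappa(J,\cF),
\]
where $\cF$ is the direct image of $\pr_2^*\cL$ from $E_0\times_{Z_0}E_0$. For
this $\cF$ we have $[\cE(J,\cF)]=[\pr_2^*\cL\otimes\cO_Y]$. So lemma
\ref{lem:knorrer} gives (\ref{eq:horja}).

Part 3 follows in the same way from the last claim of theorem \ref{thm:lg}.
\end{proof}

\begin{corollary}\label{cor:rigid}
\
\begin{enumerate}
\item Suppose that an equivariant kernel on $X\times_QX$ induces the monodromy
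of a loop on the group (\ref{eq:equiv}). Then it induces, through $\Mir$, the
monodromy of that loop on all of $K^*(M)$.
\item Under $\Mir$, the monodromy groups of the two mirror families commute.
Thus $\pi_1(\cM_\cA)\times\pi_1(\cM_\cB)$ acts on $K^*(W)$.
\end{enumerate}
\end{corollary}

\begin{proof}
By theorem \ref{thm:path}, a kernel as in part 1 has the class
$\kappa_\gamma$. For part 2, write $K^*(W)$ as the cohomology of
$\Gamma_c(Q,\KU_{H_b}\otimes\cK_X)$. Transport in $b$ is defined by morphisms of
the first factor, and $\Phi_{\kappa_\gamma}$ by an endomorphism of the second.
\end{proof}

\begin{remark}
The classes treated in \cite{H1} can be located in (\ref{eq:mir}). Replace
$\check X$ by its dense torus $\check O$. The first two arrows then give an
isomorphism $K_c^*(\check O\cap H_a)\cong K_c^{*-n}(X)$. By (\ref{eq:eta}), the
composite of $\KU_Q\to\KU_{H_b}$ with $\check\eta_b$ is the morphism induced by
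$\check O\subset\check X$. Hence $\Mir$ maps the classes of cycles in the dense
torus, whose periods solve the GKZ system, onto the image of $K^*(\PP)$ in
$K^*(W)$. The toric part of $W$ thus has its expected mirror.
\end{remark}

\begin{example}\label{ex:octic}
Let $W$ be the resolved octic in $\PP(2,2,2,1,1)$, one of the two-parameter
examples of \cite{H1}. Let $F$ be the edge that contracts the ruled surface
$j:E\to W$ by $r:E\to Z$ onto a curve of genus three. By (\ref{eq:horja}),
\[
\Phi_{\cE^\bullet(F)}(\beta)=\beta+\cO(E)\cdot j_*r^*r_*j^*\beta .
\]
The bundle $\cO(-E)$ has degree two on the fibres of $r$. So
$r_*j^*j_*r^*=-2$ on $K^1(Z)=\ZZ^6$. The odd rational cohomology of $W$ is
$H^3$, on which line bundles act trivially. The kernel therefore acts on
$H^3(W,\mathbb Q)$ as an involution whose $(-1)$-eigenspace has dimension six.
By theorem \ref{thm:main}, the loop $\gamma_F$ acts in the same way on the
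\emph{even} cohomology of $M$. The periods of the holomorphic form detect
neither of these two actions.
\end{example}

\end{document}
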